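# The Lang–Trotter asymptotic and cyclic reductions for elliptic curves over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be any non-isotrivial elliptic curve over a global function field with constant field $\mathbb F_q$ of characteristic $p\ge5$. We count the places of degree $n$ at which $E$ has a prescribed Frobenius trace $a$. We prove the Lang–Trotter formula for every $a$ prime to $p$ in the Hasse interval, apart from $O(q^{\varepsilon n})$ values and an explicit set of $O(q^{n/4})$ values that is empty unless $q^n$ is a square. The places may also be required to lie in an arithmetic progression and to give cyclic reduction.

We also show that the explicit set cannot be removed, because it carries a reciprocity obstruction which the division fields of $E$ do not detect. The main ingredient is a classification of the Hecke-stable covers of modular curves in characteristic $p$.

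## 1. Introduction and statement of results

Serre's cyclicity problem asks how often the reductions of an elliptic curve are cyclic. The Lang–Trotter problem [LT] asks how often their Frobenius trace takes a given value. Over function fields, questions of the first kind yield to the Chebotarev density theorem. For example, Jha, Saha and Vatwani [JSV] treat cyclicity of Drinfeld modules in arithmetic progressions in this way. Questions of the second kind do not. About $q^{n/2}/n$ places of degree $n$ should have a given trace, and the Riemann hypothesis leaves an error of that size in a single Chebotarev count. Katz [Ka] solved the problem for universal curves over modular curves and asked what happens in general. In this paper we treat arbitrary non-isotrivial curves.

### 1.1. Notation and setup

Let $K$ be a global function field with full constant field $\mathbb F_q$ of characteristic $p\ge 5$, and let $E/K$ satisfy $j(E)\notin\mathbb F_q$. At a place $v$ of good reduction put $a_v=q^{\deg v}+1-\#E(\mathbb F_v)$. Write
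$$Q=q^n,\qquad \mathcal T_n=\{a\in\mathbb Z: a^2<4Q,\ p\nmid a\}.$$
Fix an open and closed conjugation-stable subset $\mathcal C$ of the absolute Galois group $G_K$. For $K=\mathbb F_q(T)$, the Carlitz division fields express any arithmetic progression as a condition $\mathrm{Frob}_v\in\mathcal C$. Define
$$\pi_E(n,a;\mathcal C)=\#\{v:\deg v=n,\ \mathrm{Frob}_v\in\mathcal C,\ a_v=a\}.$$
Let $\pi_E^{\rm cyc}(n,a;\mathcal C)$ count those $v$ for which $E(\mathbb F_v)$ is also cyclic.

Let $\mu_n$ be the invariant probability measure on the coset $G_K^{(n)}$ of elements that act on $\overline{\mathbb F}_q$ as the $Q$-th power. For $g$ in this coset, define $\operatorname{tr}g\in\widehat{\mathbb Z}$ as follows. Its component at $\ell\ne p$ is the trace of $g$ on $T_\ell E$. Its component at $p$ is $u+Q/u$, where $g$ acts on $T_pE\cong\mathbb Z_p$ by $u$. The Lang–Trotter density is
$$\delta_E(n,a;\mathcal C)=\lim_{z\to\infty}\lim_{m\to\infty}M\,\mu_n\{g\in\mathcal C:\operatorname{tr}g\equiv a \bmod M\},\qquad M=\prod_{\ell\le z}\ell^m. \tag{1.1}$$
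Define $\delta_E^{\rm cyc}$ by also requiring $g$ to act nontrivially on $E[\ell]$ for every prime $\ell\ne p$. We omit $\mathcal C$ when $\mathcal C=G_K$.

Call $a\in\mathcal T_n$ *admissible in degree $n$* if $a=\operatorname{tr}g$ for some $g\in G_K^{(n)}$. Call it *$B$-special* if $Q$ is a square and one of $2\sqrt Q\pm a$ has the form $ds^2$ with $d\mid B$. There are $O_B(Q^{1/4})$ such traces. Implied constants may depend on $E,K,\mathcal C$ and $\varepsilon$.

### 1.2. Summary of results

The curve $E$ makes $K$ a finite cover of the moduli stack of elliptic curves, and we must count the rational points of this cover above one isogeny class. An isogeny class is preserved by many Hecke correspondences. We determine the part of the cover that is stable under them, and prove that the translates of the remaining part are jointly linearly disjoint. A high moment estimate then shows that the remaining part is equidistributed on all but very few isogeny classes.

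The stable part consists of the division fields and one further quadratic extension. The former give the main term, and the latter is responsible for the special traces.

### 1.3. Statement of results

**Theorem 1.1.** *There is an integer $B=B(E,\mathcal C)$ with the following property. For every $\varepsilon>0$ there is $\kappa>0$ such that, for $n\ge2$,*
$$\pi_E(n,a;\mathcal C)=\delta_E(n,a;\mathcal C)\,\frac{\sqrt{4Q-a^2}}{2\pi n}+O\big(\sqrt Q\,\exp(-\kappa n/\log n)\big) \tag{1.2}$$
*for all $a\in\mathcal T_n$ that are not $B$-special, with $O(Q^\varepsilon)$ exceptions. The same holds for $\pi_E^{\rm cyc}$ with density $\delta_E^{\rm cyc}$.*

Proposition 6.1 shows that $\delta_E(n,a)\gg1/n$ for all but $O(1)$ admissible traces. For these, (1.2) with $\mathcal C=G_K$ is a true asymptotic formula when, for instance, $|a|\le\sqrt Q$. Because the exceptional set is so small, the trace can be restricted to very sparse sets.

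**Corollary 1.2.** *Let $\mathcal A_n\subset[-\sqrt Q,\sqrt Q]$ be a set of traces admissible in degree $n$, of which $s_n$ are $B$-special. If $|\mathcal A_n|\ge Q^\varepsilon(1+s_n)$, then as $n\to\infty$,*
$$\#\{v:\deg v=n,\ a_v\in\mathcal A_n\}\sim\sum_{a\in\mathcal A_n}\delta_E(n,a)\frac{\sqrt{4Q-a^2}}{2\pi n}\gg\frac{|\mathcal A_n|\sqrt Q}{n^2}.$$

Together with Proposition 6.1(iii), this shows that for large $n$ every subinterval of $[-\sqrt Q,\sqrt Q]$ of length $Q^\varepsilon$ contains the trace of a place of degree $n$. It also shows that $a_v$ is prime infinitely often unless congruences forbid it.

**Corollary 1.3.** *Consider the integers $a$ prime to $p$ such that, for every $M$, infinitely many places satisfy $a_v\equiv a\pmod M$. All but $O(X^\varepsilon)$ of those with $|a|\le X$ are Frobenius traces of $E$.*

The special traces must be excluded from Theorem 1.1.

**Theorem 1.4.** *For every $p\ge5$ there is a non-isotrivial $E/K$ such that, for infinitely many $n$, there are $\gg Q^{1/4}/n$ traces $|a|\le\sqrt Q$ that are admissible in degree $n$ and have $\pi_E(n,a)=0$.*

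Our last result is a congruence subgroup theorem in characteristic $p$. Let $F$ be the union of the function fields of the modular curves $X(N)$ over $\overline{\mathbb F}_p$, with $p\nmid N$. Let $F_\infty$ be its compositum with the function fields of the Igusa curves. View these as fields of series in the Tate parameter $t$, and put
$$F^\natural=F_\infty(\eta(t)),\qquad \eta(t)=t^{1/24}\prod_{m\ge1}(1-t^m).$$

**Theorem 1.5.** *If a finite Galois extension of $F$ is stable under $\mathrm{SL}_2(\mathbb Q_\ell)$ for one prime $\ell\nmid6p$, then it is contained in $F^\natural$.*

**Remark.** The $O(Q^\varepsilon)$ exceptions in Theorem 1.1 are not located. We therefore do not prove that one fixed $a$ occurs in infinitely many degrees, which is the qualitative conjecture of [Ka].

Section 2 discusses earlier work, and Section 3 collects preliminaries. Theorems 1.5 and 1.1 are proved in Sections 4 and 5. Section 6 studies the density and proves the remaining statements.

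## 2. Surrounding literature

### 2.1. Cyclicity and Frobenius traces

Cojocaru and Tóth [CT] studied cyclicity for elliptic curves over function fields, and [JSV] surveys the corresponding work on Drinfeld modules and arithmetic progressions. Pacheco [Pa] proved upper bounds for the number of places with a given trace. Gekeler [Ge] expressed the size of an ordinary isogeny class as a product of local densities, and Achter and Gordon [AG] proved this over all finite fields.

For universal curves over modular curves, the count reduces to class numbers [Ka]. Katz explains, following Deligne, that no exact formula depending only on the Galois image can hold for general curves, and he asks about an asymptotic one. Theorem 1.1 supplies such a formula outside a very small set. Theorem 1.4 shows that it cannot hold uniformly in $a$.

### 2.2. Sources of the method

Serre (in [Th]) and Berger [Be] used the congruence subgroup property to show that noncongruence covers over $\mathbb C$ are moved by Hecke correspondences. Independence of the translates is central to the work of Calegari, Dimitrov and Tang [CDT]. Our Lemma 3.1 is close to these arguments and to Deligne's theorem on central extensions [De].

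The divisor argument in Section 4.1 is a form of Krishnamoorthy's theorem that a correspondence without a core has at most one étale clump [Kr], which generalizes a result of Hallouin and Perret. Lemma 3.3 adapts the $\theta$-cycles of Tate and Jochnowitz [Jo]. The moment argument follows the pattern of Davenport–Erdős and Burgess, and the use of the large sieve to find split primes goes back to Linnik. The obstruction in Theorem 1.4 resembles the one found for Apollonian packings in [HKRS].

## 3. Notation and preliminaries

### 3.1. The modular tower

Put $k=\overline{\mathbb F}_p$ and $S_\ell=\mathrm{SL}_2(\mathbb Q_\ell)$. The group $S_\ell$ is perfect and has no proper subgroup of finite index. Let $\Omega\supset F^\natural$ be a separable closure of $k(j)$. A Galois extension of $F$ is *stable* under a group of automorphisms of $F$ if all their extensions to $\Omega$ preserve it.

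Let $F_s/F$ be the Igusa extension of level $p^s$. By Igusa's theorem [KM, Ch. 12], $F_\infty/F$ has group $\mathbb Z_p^\times$ and is totally ramified at the supersingular places. The prime-to-$p$ adelic group $\mathrm{SL}_2(\mathbb A_f^p)$ acts on $F_\infty$, commuting with $\mathbb Z_p^\times$. It fixes the Hasse invariant $A$ and the differential $dt/t$. Put
$$e=24(p-1),\qquad J=A^{12}/\Delta^{p-1}\in\mathbb F_p(j),\qquad y=1/\eta(t),$$
so that $y^e=J$. Since $\eta^2$ has weight $1$ and level $12$, we have $F_1=F(y^2)$. The function $y^{2(p-1)}=A/\eta^{2(p-1)}\in F$ has simple zeros at the supersingular places. Hence $[F(y):F]=2(p-1)$ and $[F^\natural:F_\infty]=2$.

For $p\nmid d$, let $V_d$ be the substitution $t\mapsto t^d$, extended from $F^\natural$ to $\Omega$. It preserves $F$ and each $F_s(y)$. The group $S_\ell$ is generated by $\mathrm{SL}_2(\mathbb Z_\ell)$ and its conjugate by $V_\ell$, so $F_s(y)$ is $S_\ell$-stable.

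For $(d,6p)=1$, put $\vartheta_d=\eta(t^d)/\eta(t)$. By the transformation law of $\eta$, this is a modular unit for elliptic curves $E'$ with a level $12$ structure and an embedding $\iota:\mu_d\to E'$. It satisfies
$$\vartheta_d(E',c\iota)=\Big(\frac cd\Big)\vartheta_d(E',\iota),\qquad J(E'/\iota\mu_d)=J(E')\,\vartheta_d(E',\iota)^{-e}. \tag{3.1}$$
If $d\equiv1\pmod{24}$, the level $12$ structure is unnecessary and $\vartheta_d$ is defined over $\mathbb F_p$.

### 3.2. The moduli stack and isogeny classes

Let $\mathcal M$ be the moduli stack of elliptic curves over $\mathbb F_q$. Let $\Pi$ be the inverse limit of the fundamental groups of its nonempty open substacks. By Igusa's theorem, the action on torsion points and constants maps $\Pi$ onto
$$\Pi^\flat=\{(\gamma,u,m)\in\mathrm{GL}_2(\widehat{\mathbb Z}^{(p)})\times\mathbb Z_p^\times\times\widehat{\mathbb Z}:\det\gamma=q^m\}.$$
The kernel is $\mathcal N_\infty=\mathrm{Gal}(\Omega/F_\infty)$. Its index two subgroup $\mathcal N^\natural=\mathrm{Gal}(\Omega/F^\natural)$ is normal in $\Pi$.

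For $a\in\mathcal T_n$, let $\varpi$ be a root of $X^2-aX+Q$. The elliptic curves over $\mathbb F_Q$ with trace $a$ are partitioned into sets $I(a,\mathcal O)$ according to their endomorphism ring $\mathcal O\supset\mathbb Z[\varpi]$. A starred sum gives each object the weight $1/|\mathrm{Aut}|$. We use the following classical facts (see [Wa]).

* **(I1)** The total weight of $I(a,\mathcal O)$ is $m(\mathcal O)=|\mathrm{Pic}\,\mathcal O|/|\mathcal O^\times|$. For $E'\in I(a,\mathcal O)$ and $\ell\ne p$, we have $T_\ell E'\cong\mathcal O\otimes\mathbb Z_\ell$. An invertible ideal $\mathfrak n$ permutes $I(a,\mathcal O)$ by $E'\mapsto E'/E'[\mathfrak n]$.
* **(I2)** The total weight $h(a)=\sum_{\mathcal O}m(\mathcal O)$ is $O(\sqrt Q\,n^2)$.
* **(I3)** A given field equals $\mathbb Q(\varpi)$ for at most six $a\in\mathcal T_n$, because $(\varpi)$ is a power of a prime above $p$.

### 3.3. Covers that lift to characteristic zero

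Let $F_{\mathbb C}$ be the field of complex modular functions for congruence subgroups. We use two theorems.

* **(Mennicke, Serre [Se])** Every finite index subgroup of $\mathrm{SL}_2(\mathbb Z[1/\ell])$ contains a principal congruence subgroup.
* **(Moore [Mo])** Exactly two classes of topological central extensions of $\mathrm{SL}_2(\mathbb A_{\mathbb Q})$ by the circle group $\mathbb T$ split over $\mathrm{SL}_2(\mathbb Q)$.

**Lemma 3.1.** *Let $\Lambda$ have finite index in $\mathrm{SL}_2(\mathbb Z[1/\ell])$.*

*(i) Let $f\neq0$ be meromorphic on the upper half plane, and let $w\in\mathbb Q$. Suppose that some power $f^m$ is a meromorphic congruence modular form of integral weight $mw$, and that $(f|_wg)/f\in F_{\mathbb C}$ for all $g\in\Lambda$. Then $2w\in\mathbb Z$ and $f/\eta^{2w}\in F_{\mathbb C}$.*

*(ii) A finite Galois extension $Z/F_{\mathbb C}$ that is $\Lambda$-stable and consists of modular functions for finite index subgroups of $\mathrm{SL}_2(\mathbb Z)$ is trivial.*

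*Proof.* (i) Let $\mathcal Y$ be the group of pairs $(f,w)$ satisfying the hypotheses for some $\Lambda$, modulo congruence forms of integral weight. The slash operator makes $\mathrm{SL}_2(\mathbb Q)$ act on $\mathcal Y$.

The group $\mathrm{SL}_2(\mathbb A_f)$ acts on congruence forms. The pairs $(g,u)$ with $g\in \mathrm{SL}_2(\mathbb A_f)$, $u\in F_{\mathbb C}$ and $u^m=(f^m|g)/f^m$ form a central extension $\widetilde G_f$ of an open subgroup $G_f$ by $\mu_m$. We topologize it by declaring the subgroup of pairs $(g,1)$ open. Since $G_f\supset\Lambda$, strong approximation gives $G_f\supset S_\ell$. Let $c(f)\in H^2(S_\ell,\mathbb T)$ be the class of the extension over $S_\ell$. We obtain an $\mathrm{SL}_2(\mathbb Q)$-invariant homomorphism
$$\mathcal Y\to\mathbb Q/\mathbb Z\times H^2(S_\ell,\mathbb T),\qquad(f,w)\mapsto(w,c(f)). \tag{3.2}$$

We claim that it is injective. Suppose $w\in\mathbb Z$ and $c(f)=0$. Because $S_\ell$ is perfect, the splitting over $S_\ell$ takes values in $\widetilde G_f$, and it commutes with $g\mapsto(g,1)$ on a small compact open subgroup $K'$ away from $\ell$. This gives a continuous splitting over $S_\ell\times K'$. On the rational elements of this group, $g\mapsto(g,(f|_wg)/f)$ is a second splitting. The two agree on a finite index subgroup, hence on a congruence subgroup. By continuity, $f|_wg=f$ on some $\Gamma(N)$, which proves the claim.

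It follows that $\mathrm{SL}_2(\mathbb Q)$ acts trivially on $\mathcal Y$, so $G_f=\mathrm{SL}_2(\mathbb A_f)$. For rational $g$, a branch of $(cz+d)^w$ determines an element $(g,(f|_wg)/f)$ of $\widetilde G_f$. Combining $\widetilde G_f$ with the cover of $\mathrm{SL}_2(\mathbb R)$ formed by these branches, we get an extension of $\mathrm{SL}_2(\mathbb A_{\mathbb Q})$ that splits over $\mathrm{SL}_2(\mathbb Q)$. Its class determines the image of $(f,w)$ under (3.2). Moore's theorem gives $|\mathcal Y|\le2$, and $(\eta,\frac12)$ is the nontrivial element.

(ii) A finite index subgroup $\Lambda'\subset\Lambda$ centralizes $\mathrm{Gal}(Z/F_{\mathbb C})$. It contains some $\Gamma(N)$, whose image in $\mathrm{Gal}(Z/\mathbb C(X(N)))$ is dense. Hence $\mathrm{Gal}(Z/F_{\mathbb C})$ is abelian. Apply (i), with $w=0$ and the group $\Lambda'$, to its eigenvectors in $Z$. ∎

**Lemma 3.2.** *Let $\ell\ne p$, and let $\mathcal G\subset\mathrm{SL}_2(\mathbb A_f^p)$ be an open subgroup containing $S_\ell$.*

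*(i) A $\mathcal G$-stable finite Galois extension of $F$ that is tame at the cusps and unramified elsewhere is trivial.*

*(ii) Let $p\nmid m$, and let $f\in F^\times$ satisfy $gf/f\in F^{\times m}$ for all $g\in\mathcal G$. Suppose that, modulo $m$, the order of $f$ is $0$ at every ordinary place and is a constant $b$ at every supersingular place. Then $f^{1/m}\in F(y)$.*

*Proof.* Étale covers of $Y(N)_k$ that are tame at the cusps, and isomorphisms between them, lift uniquely over the Witt ring $W(k)$. The lift has the same geometric components and the same ramification indices at the cusps [SGA1, XIII]. Fix an embedding $W(k)\to\mathbb C$. The Hecke maps $Y(N')\to Y(N)$ are finite étale over $W(k)$, so isomorphisms between Hecke pullbacks pass to $\mathbb C$.

If a lifted cover splits over $F_{\mathbb C}$, then it splits at a level prime to $p$, by Wohlfahrt's theorem that the level of a congruence subgroup is governed by its cusp widths [Wo]. The original cover then splits over $F$. Thus (i) follows from Lemma 3.1(ii).

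For (ii), put $f_0=fy^{-2(p-1)b}$. The $\mu_m$-torsor of roots of $f_0$ is unramified away from the cusps, so it lifts to the torsor of roots of some $\tilde f_0\in F_{\mathbb C}$. Since $A$ is invariant,
$$gf_0/f_0\equiv\big((\eta^2|g)/\eta^2\big)^{(p-1)b}\pmod{F^{\times m}},$$
and this isomorphism of torsors lifts. So Lemma 3.1(i) applies to $(\tilde f_0\eta^{-2(p-1)b})^{1/m}$. It gives $m\mid2(p-1)b$ and $\tilde f_0\in F_{\mathbb C}^{\times m}$. Hence $f_0\in F^{\times m}$, and (ii) follows. ∎

### 3.4. A local lemma

Write $\wp(b)=b^p-b$. The *pole order* of a Laurent series is minus its valuation.

**Lemma 3.3.** *Let $\theta$ be a continuous $k$-derivation of $L=k((x))$ with $\theta^p=\theta$ and $\theta x\in x^{-p}k[[x^{p-1}]]^\times$. Let $g_1,g_2$ be continuous $k$-automorphisms that commute with $\theta$ and with $x\mapsto cx$ for $c\in\mathbb F_p^\times$. Suppose that*
$$g_1x=\zeta x+\cdots,\qquad g_2x=x+\beta x^p+\cdots,$$
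*where $\zeta$ has order $p+1$ and $\beta\ne0$. Then at most $p$ classes in $L/\wp L$ are fixed by both $g_1$ and $g_2$.*

*Proof.* Each class has a unique representative $\sum c_ix^{-i}$ with $i>0$ and $p\nmid i$. The operator $\theta$ raises pole orders by at most $p+1$, and $g_2-1$ lowers them by at least $p-1$. In both cases equality holds exactly when the pole order is prime to $p$.

The fixed classes form a direct sum of eigenspaces for $\mathbb F_p^\times$. Let $h$ represent a nonzero fixed eigenclass, with pole order $s$. Invariance under $g_1$ gives $p+1\mid s$. Write $(g_2-1)h=\wp(b)$. Then $b$ has pole order $s'$ with $ps'=s-(p-1)$. Therefore
$$s\equiv p^2-1\pmod{p(p+1)}. \tag{3.3}$$

Let $d_j$ be the pole order of $\theta^jh$. Then $d_p=d_1$ and $d_{j+1}\equiv d_j+2\pmod{p-1}$. If $p$ divided all of $d_1,\dots,d_{p-1}$, each $(d_{j+1}-d_j)/p$ with $1\le j\le p-1$ would be an integer at most $1$ and congruent to $2$ modulo $p-1$. It would then be negative, which contradicts $d_p=d_1$. So $p\nmid d_j$ for some $1\le j\le p-1$.

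From $(g_2-1)\theta^jh=-\theta^jb$ we get $d_j\le s'+j(p+1)+p-1$. Also $h-\theta^{p-1}h$ is killed by $\theta$, so it is a $p$-th power, and $d_{p-1}\ge s$. Hence
$$s\le d_{p-1}\le s'+(p-1)(p+1)+p-1.$$
This gives $s'\le p+1$, and (3.3) forces $s=p^2-1$. In particular, only the trivial eigenspace occurs. Every nonzero fixed class therefore has a representative in $k[x^{-(p-1)}]$ with pole order $p^2-1$.

Let $h,h'$ be two such representatives, with leading coefficients $c,c'$. It suffices to show that $c/c'\in\mathbb F_p$. Suppose not, and put $h''=c'h-ch'$. The series $b$ above begins with $(c\beta)^{1/p}x^{-(p-1)}$. So $(g_2-1)h''$ is a $p$-th power plus a series of pole order exactly $p-1$.

Now $h''$ has pole order $i(p-1)$ with $1\le i<p$. Thus $(i-1)(p-1)$ is either $p-1$ or a positive multiple of $p$, which forces $i=2$. As $p+1\nmid2(p-1)$, the series $(g_1-1)h''$ has pole order $2(p-1)$. But invariance under $g_1$ makes it a $p$-th power plus a series of pole order less than $p$. This is a contradiction. ∎

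## 4. Proof of Theorem 1.5

Let $Z/F$ be finite, Galois and $S_\ell$-stable. We may assume that $y\in Z$. Put $\Gamma=\mathrm{Gal}(Z/F)$. Choose $N$ with $12\mid N$ and $p\nmid N$ such that $Z=Z_1F$, where $Z_1/k(X(N))$ is Galois with group $\Gamma$ and $y\in Z_1$. Let $\mathcal G=S_\ell\times K'$, where $K'$ is the principal congruence subgroup of level $N$ away from $\ell p$.

Let $H$ be the group of automorphisms of $Z$ that commute with $\Gamma$ and act on $F_1$ as an element of $\mathcal G$. It contains $\mathrm{Gal}(Z/Z_1)$. We claim that $H\to\mathcal G$ is surjective. Among all lifts of elements of $S_\ell$ to $Z$, the centralizer of $\Gamma$ has finite index, so it maps onto $S_\ell$. Its derived subgroup also maps onto $S_\ell$. This subgroup lies in $H$, because the lifts to $F_1$ form the group $S_\ell\times\mathbb F_p^\times$. The claim follows.

### 4.1. Ramification

*Ordinary places.* The places of $F$ that ramify in $Z$ lie above finitely many $j$-invariants and form an $S_\ell$-stable set. An ordinary curve has infinitely many non-isomorphic quotients by cyclic subgroups of orders $\ell^{2i}$. So ordinary places are unramified.

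*Cusps.* Normalize the cuspidal valuations of $Z$ by $w(j)=-1$. Suppose that $\sigma\in\Gamma\setminus\{1\}$ lies in the wild inertia group of $w$, and put
$$i(w)=\inf_{f\in Z^\times}w(\sigma f/f-1).$$
Since $Z/Z_1$ is tame, the infimum is attained at a uniformizer of $Z_1$. Hence $i(w)>0$, and it takes finitely many values as $w$ ranges over such valuations.

For $h\in H$ we have $w\circ h=cw'$, where $c=-w(hj)$ and $w'$ is another such valuation. Since $h$ commutes with $\sigma$, we get $i(w)=c\,i(w')$. The isogenies of a Tate curve show that $c$ takes every value $\ell^{2i}$, a contradiction. So $Z/F$ is tame at the cusps.

*Supersingular places.* We show that $H$ is transitive on the supersingular places of $Z$. Two distinct orbits would be the preimages of disjoint nonempty finite sets $D_1,D_2$ of places of $Z_1$. Degree zero divisor classes over $k$ are torsion, so a positive multiple of $|D_2|D_1-|D_1|D_2$ is the divisor of some $f\in Z_1$. As $Z/Z_1$ is unramified away from the cusps, $hf/f$ has no zeros or poles for $h\in H$. It is therefore a root of unity.

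Choose $h$ above a rational matrix $\mathrm{diag}(\ell^i,\ell^{-i})\in\mathcal G$ with $i\neq0$. It acts on $F$ by $t\mapsto t^{\ell^{\pm2i}}$, which fixes only constants. Some power $f^m$ is fixed by $h$, so its characteristic polynomial over $F$ has constant coefficients. Then $f$ is constant, a contradiction.

Since $H$ commutes with $\Gamma$, all supersingular places have the same inertia group $I$. Thus $I$ is normal, and Lemma 3.2(i) gives $Z^I=F$. Hence $Z/F$ is totally ramified at the supersingular places. In particular, $\Gamma$ has a normal Sylow $p$-subgroup $P$ with cyclic quotient.

### 4.2. The tame quotient

Write $Z^P=F(f^{1/m})$ with $m=[\Gamma:P]$. Since $H$ commutes with $\Gamma$, we have $gf/f\in F^{\times m}$ for all $g\in\mathcal G$. By Section 4.1, the orders of $f$ satisfy the hypothesis of Lemma 3.2(ii). Therefore $Z^P=F(y)$.

### 4.3. The wild subgroup

Fix a supersingular place of $F$, with elliptic curve $E_0$. Let $\omega_0$ be a local generator of the Hodge bundle, and put $x=A^{1/(p-1)}/\omega_0$ and $u=x^{p-1}$. The completions of $F$, $F_1$ and $F(y)$ are $k((u))$, $k((x))$ and $k((\sqrt x))$. The Kodaira–Spencer isomorphism gives $dt/t\in x^2k[[u]]^\times du$. So $\theta=t\,d/dt$ satisfies the hypotheses of Lemma 3.3.

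Let $D^1$ be the norm one group of $\mathrm{End}(E_0)\otimes\mathbb Q$. It embeds in $\mathrm{SL}_2(\mathbb A_f^p)$ and fixes the place. By Serre–Tate theory, it acts on $k[[u]]$ through the action of $D_p^1$ on deformations of the formal group of $E_0$. By strong approximation, $D^1\cap\mathcal G$ is dense in $D_p^1$.

We can therefore choose $g_1,g_2\in D^1\cap\mathcal G$ such that $g_1$ acts on the cotangent line of $E_0$ with order $p+1$, and $g_2-1$ is a uniformizer of the division algebra $D_p$. Then $\mathbb Z_p[g_2]$ is the ring of integers of a ramified quadratic field. The locus to which its action deforms is the canonical lifting $\operatorname{Spf}(\mathbb Z_p[g_2]\otimes W(k))$ [Gr], which has length $2$ modulo $p$. Thus $g_2u-u$ has valuation $2$, and $g_2x=x+\beta x^p+\cdots$ with $\beta\ne0$.

Lift $g_1,g_2$ to $H$. By total ramification, $\mathrm{Hom}(P,\mathbb F_p)$ embeds in the group of Artin–Schreier classes of $k((\sqrt x))$ fixed by these lifts. Split this group into its even and odd parts under $\sqrt x\mapsto-\sqrt x$. To first order, the lift of $g_1$ multiplies $\sqrt x$ by a root of unity of even order, so the odd part vanishes. The even part has order at most $p$ by Lemma 3.3. Hence $P$ is cyclic.

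Finally, apply this conclusion to $ZF_s$, where $p^{s-1}\ge|P|$. The group $\mathrm{Gal}(ZF_s/F(y))$ is cyclic, and its exponent is $p^{s-1}=[F_s(y):F(y)]$. So $Z\subset F_s(y)$. ∎

### 4.4. Linear disjointness of Hecke translates

**Proposition 4.1.** *Let $Z_0/k(j)$ be a finite Galois extension, and put $Z=Z_0F^\natural$. If $N$ is squarefree and prime to $6p[Z_0:k(j)]$, then the fields $V_dZ$, for $d\mid N$, are jointly linearly disjoint over $F^\natural$.*

*Proof.* Let $Z'=\prod_{d\mid N}V_dZ$, and let $\ell\nmid6pN[Z_0:k(j)]$ be prime. By induction it suffices to show that $R=Z'\cap V_\ell Z'$ equals $F^\natural$. Note that $R$ is Galois over $F$.

We have $Z'=Z_0'F^\natural$, where $Z_0'/k(X_0(N))$ is Galois of degree prime to $\ell$. The group $\mathrm{SL}_2(\mathbb Z_\ell)$ is generated by pro-$\ell$ subgroups, and these lift to pro-$\ell$ subgroups of $\mathrm{Gal}(\Omega/k(X_0(N)))$. The lifts fix $Z_0'$ pointwise, so they commute with $\mathrm{Gal}(Z'/F^\natural)$ and preserve every field between $F^\natural$ and $Z'$.

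Hence $R$ and $V_\ell^{-1}R$ are both $\mathrm{SL}_2(\mathbb Z_\ell)$-stable, so $R$ is $S_\ell$-stable. The profinite group $\mathrm{Gal}(R/F)$ is finitely generated, so it has a basis of open characteristic subgroups. Theorem 1.5 applies to their fixed fields and gives $R=F^\natural$. ∎

## 5. Proof of Theorem 1.1

If $j(E)\in K^p$, then $E$ is the Frobenius twist of a curve over $K$ with the same Galois action on torsion points and the same groups of points. We may therefore assume that $j(E)\notin K^p$. Then $E$ defines a finite étale map $U\to\mathcal M^\circ$ from a model of $K$ to an open substack of the ordinary locus. This identifies $G_K$ with an open subgroup of $\Pi$.

Put $\varphi=\mathrm{Ind}_{G_K}^\Pi\mathbf 1_{\mathcal C}$. Let $G$ be a finite quotient of $\Pi$ through which $\varphi$ and the action on $3$-torsion both factor. Shrink $\mathcal M^\circ$ so that $G$ is a quotient of its fundamental group. For a class function $\psi$ on $G$ and a curve $E'/\mathbb F_Q$, let $\psi(E')$ be the value of $\psi$ at the Frobenius of $E'$, or $0$ if $E'\notin\mathcal M^\circ$. Put
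$$\Sigma(\psi;a,\mathcal O)=\sideset{}{^*}\sum_{E'\in I(a,\mathcal O)}\psi(E').$$

Discard the $O(1)$ traces of curves outside $\mathcal M^\circ$. For the other traces, $\Sigma(\varphi;a,\mathcal O)$ is the number of points of $U(\mathbb F_Q)$ with Frobenius in $\mathcal C$ and fibre in $I(a,\mathcal O)$.

Let $\varphi^\natural$ and $\varphi^+$ be the averages of $\varphi$ over the cosets of $\mathcal N^\natural$ and $\mathcal N_\infty$, respectively. Write
$$\varphi=\varphi^++\varphi^-+\psi,\qquad\varphi^-=\varphi^\natural-\varphi^+,\qquad\psi=\varphi-\varphi^\natural. \tag{5.1}$$

Let $B=B'p^s$ be a multiple of $pe$, with $p\nmid B'$. A *marking* of an ordinary curve $E'$ consists of a basis of $E'[B']$, an embedding $\mu_{p^s}\to E'$, an $\mathbb F_q$-embedding of $\mathbb F_{q^B}$ in the base field, and an $e$-th root of $J(E')$. As $B$ varies, the kernels of the actions of $\Pi$ on markings intersect in $\mathcal N^\natural$. Fix $B$ such that $\varphi^\natural$ factors through this action. Discard also the traces with $\mathbb Q(\varpi)\subset\mathbb Q(\zeta_B)$. By (I3), there are $O(1)$ of them.

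### 5.1. Main term

Let $\varphi^\flat$ be the average of $\varphi^+$ under conjugation by $\mathrm{GL}_2(\widehat{\mathbb Z}^{(p)})$. Let $\gamma_{\mathcal O}\in\Pi^\flat$ be the element of degree $n$ given by multiplication by $\varpi$ on $\mathcal O\otimes\widehat{\mathbb Z}^{(p)}$ and by the $p$-adic unit root of $X^2-aX+Q$.

Let $\xi=1$ for $\pi_E$. For $\pi_E^{\rm cyc}$, let $\xi$ be the indicator of the condition that $\gamma\not\equiv1\pmod\ell$ for all $\ell\ne p$. In degree $n$ this involves only the primes dividing $Q-1$. A curve in $I(a,\mathcal O)$ has a cyclic group of points exactly when this condition holds for $\gamma_{\mathcal O}$. Let $\delta$ be the corresponding density.

**Lemma 5.1.** *For every $a\in\mathcal T_n$, the limit defining $\delta$ exists, and*
$$\sum_{\mathcal O}m(\mathcal O)\,\xi(\gamma_{\mathcal O})\,\varphi^\flat(\gamma_{\mathcal O})=\delta\,\frac{\sqrt{4Q-a^2}}{2\pi}. \tag{5.2}$$
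*If $a$ has not been discarded, then $\Sigma(\varphi^+;a,\mathcal O)=m(\mathcal O)\varphi^\flat(\gamma_{\mathcal O})$.*

*Proof.* Let $\nu_n$ be the invariant probability measure on the degree $n$ coset of $\Pi^\flat$. It is a product over primes. Gekeler's formula [Ge, AG] states that
$$h(a)=\frac{\sqrt{4Q-a^2}}{2\pi}\lim M\,\nu_n\{\operatorname{tr}\equiv a\bmod M\}, \tag{5.3}$$
with the limit taken as in (1.1).

At $\ell\ne p$, condition $\nu_n$ on $\operatorname{tr}\equiv a\pmod{\ell^m}$ and let $m\to\infty$. The characteristic polynomial map is a submersion at regular semisimple elements. So the limit is the restriction to $\mathrm{GL}_2(\mathbb Z_\ell)$ of an invariant measure on the $\mathrm{GL}_2(\mathbb Q_\ell)$-conjugacy class of $\varpi$ (see [AG, §3]). It gives the integral class of type $\mathcal O_\ell$ a mass proportional to $1/\mathrm{vol}(\mathcal O_\ell^\times)$.

By the class number formula for orders, $m(\mathcal O)$ is proportional to the product of these quantities. The left side of (5.2) therefore equals
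$$h(a)\lim\frac{\int_{\operatorname{tr}\equiv a\,(M)}\xi\varphi^\flat\,d\nu_n}{\nu_n\{\operatorname{tr}\equiv a\bmod M\}}.$$
By Frobenius reciprocity, the numerator is $\mu_n\{g\in\mathcal C:\xi(g)=1,\ \operatorname{tr}g\equiv a\bmod M\}$. Now (5.3) gives (5.2).

For the last assertion, note that Frobenius in $\Pi^\flat$ is computed in a basis with prescribed Weil pairing. An isogeny of degree $\ell\nmid B$ raises that pairing to the $\ell$-th power. By (I1), $\Sigma(\varphi^+;a,\mathcal O)$ is therefore unchanged when $\varphi^+$ is conjugated by a matrix of determinant $\ell$ modulo $B'$, for any large prime $\ell$ split in $\mathbb Q(\varpi)$. These primes meet every class in $(\mathbb Z/B')^\times$. So we may replace $\varphi^+$ by $\varphi^\flat$. ∎

### 5.2. The reciprocity term

**Lemma 5.2.** *If $a$ has not been discarded and is not $B$-special, then $\Sigma(\varphi^-;a,\mathcal O)=0$ for all $\mathcal O$.*

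*Proof.* The nontrivial element $z$ of $\mathcal N_\infty/\mathcal N^\natural$ acts on markings by negating the root of $J$, and $\varphi^-(gz)=-\varphi^-(g)$. Let $W$ be the connected component of the cover of markings that contains the standard marking of the Tate curve, with root $y$. It is Galois over $\mathcal M^\circ$.

Let $\ell\equiv1\pmod B$ be a large prime. Given $\iota:\mu_\ell\to E'$, transport a marking to $E'/\iota\mu_\ell$, dividing the root of $J$ by $\vartheta_\ell$ as (3.1) allows. This preserves the Weil pairing on $B'$-torsion, so it commutes with changes of marking. On the Tate curve, it sends the standard marking to its image under $t\mapsto t^\ell$, which lies in $W$. For large $\ell$, the cover $W$ stays connected after $\iota$ is adjoined. So the transport maps $W$ to $W$, equivariantly for the Galois group of $W$.

Now let Frobenius act on $C=\iota\mu_\ell$ by $\lambda\in\mathbb F_\ell^\times$. It multiplies $\iota$ by $\lambda/Q$, and $Q$ is a square modulo $\ell$. By (3.1), the Frobenius classes of $E'$ and $E'/C$ in $W$ agree if $\lambda$ is a square, and differ by $z$ otherwise. Thus
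$$\varphi^-(E'/C)=\Big(\frac\lambda\ell\Big)\varphi^-(E').$$

If $\sqrt\varpi\notin\mathbb Q(\varpi,\zeta_B)$, the Chebotarev theorem gives a prime $\mathfrak l$ of large prime norm $\ell\equiv1\pmod B$ modulo which $\varpi$ is a nonsquare. The permutation $E'\mapsto E'/E'[\mathfrak l]$ then negates the sum, so the sum vanishes.

Otherwise, Kummer theory gives $\varpi=d\alpha^2$ with $\alpha\in\mathbb Q(\varpi)$ and $d$ a squarefree divisor of $B$, of either sign. Then $\sqrt Q=|d|\,\mathrm N\alpha$ is rational, and $a+2d\,\mathrm N\alpha=d(\mathrm{Tr}\,\alpha)^2$. So $a$ is $B$-special. ∎

### 5.3. Error term

**Proposition 5.3.** *For each $\varepsilon>0$ there is $\kappa>0$ such that*
$$\sum_{\mathcal O}|\Sigma(\psi;a,\mathcal O)|\le\sqrt Q\exp(-\kappa n/\log n)$$
*for all but $O(Q^\varepsilon)$ values $a\in\mathcal T_n$.*

*Proof.* We may assume that $\varepsilon<1$ and that $n$ is large.

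*A moment bound.* Let $N$ be squarefree and prime to $6p|G|$, with $L$ divisors. Let $\mathcal M_0(N)$ classify pairs $(E',C)$ with $C$ cyclic of order $N$. For $d\mid N$, put $h_d(E',C)=E'/C[d]$, and define the real-valued function
$$\Psi_N(E',C)=\frac1L\sum_{d\mid N}\psi(E'/C[d]).$$
We claim that there is a constant $c$, independent of $N,r,n$, such that for every $r\ge1$,
$$\sideset{}{^*}\sum_{\mathcal M_0(N)(\mathbb F_Q)}\Psi_N^{2r}\le c^rN^2\big(r^{2r}L^{-r}Q+\sqrt Q\big). \tag{5.4}$$

Expand the power as a sum over tuples $(d_1,\dots,d_{2r})$. At most $r^{2r}L^r$ tuples have no entry that occurs exactly once. Their trivial bound gives the first term.

For the other tuples, let $\Gamma$ be the image of $\mathcal N^\natural$ in $G$. The function $\psi$ is a fixed linear combination of irreducible characters $\sigma$ of $G$ with $\sigma^\Gamma=0$. The kernel of $\mathcal N^\natural\to\Gamma$ has fixed field $Z_0F^\natural$, where $Z_0/k(j)$ is Galois of degree dividing $|G|$. At the Tate curve with $C=\mu_N$, the map $h_d$ is $V_d$. So Proposition 4.1 shows that the joint geometric monodromy of the $L$ pulled back $G$-torsors contains $\Gamma^L$. If some $d_i$ occurs exactly once, the sheaf $\bigotimes_ih_{d_i}^*\sigma_i$ therefore has no geometric invariants. The trace formula and the Riemann hypothesis bound its sum of traces by $\sqrt Q\dim H_c^1$.

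To bound this dimension, add a level $3$ structure, which can only enlarge $H^1_c$. Each $h_d$ then extends to a map to $X(3)$ of degree at most $N^2$, tame at the cusps and étale elsewhere. Hence the genus, the number of punctures, and the sum over the punctures of the largest slope are all $O(rN^2)$. The rank is at most $|G|^{2r}$. The Grothendieck–Ogg–Shafarevich formula gives $\dim H_c^1\ll rN^2|G|^{2r}$, which proves (5.4).

*Split primes.* Put $Y=n^{3/\varepsilon}$ and $m=\lceil2\log(4Q)/\log Y\rceil$, and let $\pi(Y)$ be the number of primes up to $Y$. Summing over primitive characters of conductor at most $4Q$, the large sieve gives
$$\sum_\chi\Big|\sum_{\ell\le Y}\chi(\ell)\Big|^{2m}\le2Y^m\,m!\,\pi(Y)^m.$$
So the inner sum exceeds $\pi(Y)/2$ in absolute value for at most $2(4mY/\pi(Y))^m=Q^{2\varepsilon/3+o(1)}$ characters. By (I3), for all but $O(Q^\varepsilon)$ traces $a$, at least $\pi(Y)/5$ primes $\ell\le Y$ split in $\mathbb Q(\varpi)$ and do not divide $6p|G|(4Q-a^2)$.

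*Choice of parameters.* Put
$$\nu=\lfloor\varepsilon\log Q/\log Y\rfloor,\qquad L=2^\nu,\qquad r=\lceil\log Q/\log L\rceil.$$
Then $\log L\asymp n/\log n$, $r\ll\log n$ and $Q\le L^r\le Q^{1+o(1)}$. The sum of (5.4) over all allowed $N\le Q^\varepsilon$ with $\nu$ prime factors is at most $Q^{1/2+3\varepsilon+o(1)}$.

For each remaining $a$, let $N\le Q^\varepsilon$ be a product of $\nu$ of its split primes. Let $\mathfrak n\subset\mathbb Z[\varpi]$ be the product of one prime above each of them. By (I1),
$$\Sigma(\psi;a,\mathcal O)=\sideset{}{^*}\sum_{E'\in I(a,\mathcal O)}\Psi_N(E',E'[\mathfrak n]).$$
Suppose that $\sum_{\mathcal O}|\Sigma(\psi;a,\mathcal O)|>\sqrt QL^{-\varepsilon}$. By Hölder's inequality and (I2), the curves of trace $a$ contribute at least
$$(\sqrt QL^{-\varepsilon})^{2r}h(a)^{1-2r}\ge Q^{1/2-2\varepsilon-o(1)}$$
to the left side of (5.4) for this $N$. Hence there are at most $Q^{5\varepsilon+o(1)}$ such traces. Replacing $\varepsilon$ by $\varepsilon/6$ completes the proof. ∎

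### 5.4. Final expression

Multiply $\Sigma(\varphi;a,\mathcal O)$ by $\xi(\gamma_{\mathcal O})$ and sum over $\mathcal O$. Outside the stated exceptions, (5.1), Lemmas 5.1 and 5.2, and Proposition 5.3 show that the number of relevant points of $U(\mathbb F_Q)$ is
$$\delta\,\frac{\sqrt{4Q-a^2}}{2\pi}+O\big(\sqrt Q\exp(-\kappa n/\log n)\big).$$
A point of degree $d<n$ among these has Frobenius field $\mathbb Q(\varpi)$. By (I2) and (I3) in degree $d$, there are $O(Q^{1/4}n^3)$ such points in all. Each place of degree $n$ gives $n$ of the other points, and (1.2) follows. ∎

## 6. Positivity of density

In this section $\mathcal C=G_K$.

**Proposition 6.1.** *Let $a\in\mathcal T_n$.*

*(i) We have $\delta_E(n,a)>0$ if and only if $a$ is admissible in degree $n$.*

*(ii) For all but $O(1)$ admissible $a$, we have $\delta_E(n,a)\gg1/n$.*

*(iii) There is a multiple $B_1$ of $p$ such that, for large $n$, admissibility depends only on $a$ and $n$ modulo $B_1$, and holds for at least one class of $a$.*

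*Proof.* The function $\varphi^\flat$ is nonnegative, and it is positive exactly on the conjugates of the image of $G_K$. Every element of $\Pi^\flat$ with degree $n$ and trace $a$ is conjugate to some $\gamma_{\mathcal O}$. So (5.2) gives (i).

The function $\varphi^\flat$ takes finitely many values. For fixed $a$, the value $\varphi^\flat(\gamma_{\mathcal O})$ depends only on $\gcd([\mathcal O:\mathbb Z[\varpi]],B)$. Let $\chi$ be the quadratic character of $\mathbb Q(\varpi)$. If $\mathcal O$ has conductor $f$, then $m(\mathcal O)$ is proportional to $f\prod_{\ell\mid f}(1-\chi(\ell)/\ell)$. Hence each value of the gcd that occurs carries a proportion $\gg_B1$ of $h(a)$. For admissible $a$, the sum (5.2) is thus
$$\gg h(a)\gg\sqrt{4Q-a^2}\,L(1,\chi).$$
By the Landau–Page theorem, $L(1,\chi)\gg1/n$ for all real primitive $\chi$ of conductor at most $4Q$, with at most one exception. Now (I3) gives (ii).

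The characteristic polynomial map on $\mathrm{GL}_2(\mathbb Z_\ell)$ is open. It is a submersion at nonscalar matrices, and near a scalar $\lambda$ one uses the matrices $\lambda+\ell^mX$. The image of $G_K$ in $\Pi^\flat$ is open and compact. So is its image under $(\gamma,u,m)\mapsto(\operatorname{tr}\gamma,u,m)$, which is therefore defined by congruences to a fixed modulus $B_1$. For large $n$, the unit root is congruent to $a$ modulo the $p$-part of $B_1$. Since $G_K^{(n)}$ is nonempty, (iii) follows. ∎

### 6.1. Proof of Corollary 1.2

Apply Theorem 1.1 with $\varepsilon/2$. By (I2) and (5.2), each excluded trace contributes $O(\sqrt Q\,n)$ to both sides. By Proposition 6.1(ii), all but $O(1)$ traces in $\mathcal A_n$ have main term $\gg\sqrt Q/n^2$. The excluded traces and the error terms are therefore negligible. ∎

### 6.2. Proof of Corollary 1.3

Consider the $B_1$ smallest degrees $n$ with $Q\ge X^4$. By Proposition 6.1(iii), each integer in the corollary with $|a|\le X$ is admissible in one of them. In these degrees, only $O(1)$ integers $|a|\le X$ are $B$-special, since consecutive values of $ds^2$ near $2\sqrt Q$ differ by $\gg Q^{1/4}$. Theorem 1.1 with $\varepsilon/4$ and Proposition 6.1(ii) give $\pi_E(n,a)>0$ with $O(X^\varepsilon)$ exceptions. ∎

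### 6.3. Proof of Theorem 1.4

Let $q_0$ be an even power of $p$ with $q_0\equiv1\pmod{432(p-1)}$, and put $q=q_0^2$. Let $Y/\mathbb F_q$ classify ordinary elliptic curves with an embedding of $\mu_p$ and a basis of the $12$-torsion with fixed Weil pairing. Then $y^2\in\mathbb F_q(Y)$. For $c$ equal to $1$ or to a fixed nonsquare of $\mathbb F_q$, let $E_c$ be the universal curve over
$$K_c=\mathbb F_q(Y)\big(\sqrt{cy^2}\big).$$
Since $y\notin F_\infty$, the fields $K_c$ and $\mathbb F_q(Y)$ have the same Galois image in $\Pi^\flat$.

Let $n$ be odd, and put $Q_0=q_0^n=\sqrt Q$. Let $b$ be a prime in $[\frac12\sqrt{Q_0},\frac34\sqrt{Q_0}]$ with
$$b\equiv5\pmod8,\qquad b\equiv10\pmod{27},\qquad2b\equiv1\pmod p.$$
For large $n$ there are $\gg Q^{1/4}/n$ such primes. Let $\varpi_0$ be a root of $X^2-2bX+Q_0$, and put $\varpi=\varpi_0^2$. Its trace $a=4b^2-2Q_0$ satisfies $|a|\le\sqrt Q$ and $a\equiv1\pmod p$.

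The number $\alpha=(\varpi_0-1)/6$ is an algebraic integer. Its discriminant $(b^2-Q_0)/9$ is prime to $3$ and has $2$-adic valuation $3$. So $\mathbb Z[(\varpi-1)/12]=\mathbb Z[b\alpha]$ is maximal at $2$ and $3$. It follows that a curve of trace $a$ underlies a point of $Y(\mathbb F_Q)$ exactly when its endomorphism ring is maximal at $2$ and $3$. Such curves exist, so $a$ is admissible in degree $n$ for both curves $E_c$.

At a point of $Y(\mathbb F_Q)$ above $E'$, the quadratic character of $y^2$ is $\epsilon(E')=J(E')^{(Q-1)/e}$. Any two of our curves of trace $a$ have the same endomorphism ring locally at $2$, $3$ and $p$. They are therefore related by a cyclic isogeny of degree $d$ prime to $6p$. If Frobenius acts on its kernel by $\lambda$, then (3.1) shows that the two values of $\epsilon$ differ by the factor $(\frac\lambda d)$, since $Q$ is a square.

For a prime $\ell\mid d$ we have $\lambda=\lambda_0^2$, where $\lambda_0\in\overline{\mathbb F}_\ell$ is a root of $X^2-2bX+Q_0$. Thus $2b\lambda_0=\lambda+Q_0$. If $\ell\ne b$, then $\lambda_0\in\mathbb F_\ell$. If $\ell=b$, then $\lambda=-Q_0$, which is a square because $b\equiv1\pmod 4$ and $Q_0$ is a square. In both cases $(\frac\lambda\ell)=1$.

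So $\epsilon$ is constant on the points of $Y(\mathbb F_Q)$ with trace $a$. Since $n$ is odd, for one of the two values of $c$ the function $cy^2$ is a nonsquare at all these points. For that $c$ we have $\pi_{E_c}(n,a)=0$. One fixed value of $c$ arises for at least half of the primes $b$ in infinitely many degrees $n$. ∎
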